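\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[breaklinks]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pE}{\widetilde{\mathbb{E}}}
\newcommand{\cut}{\mathrm{cut}}
\newcommand{\mc}{\mathrm{mc}}
\newcommand{\sos}{\mathrm{sos}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\adv}{\mathrm{adv}}
\newcommand{\I}{\mathcal{I}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{Exponential Lower Bounds for Approximating Max-Cut Beyond $16/17$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how well Max-Cut can be approximated in subexponential time. A lower bound that is close to exponential needs a reduction of nearly linear size. To our knowledge, the best ratio known for such reductions, and also for the sum-of-squares hierarchy of linear degree, is the ratio $16/17\approx0.941$ of H{\aa}stad and of Trevisan, Sorkin, Sudan and Williamson. We improve both bounds.

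We give a linear size reduction from Max-3Lin to Max-Cut with completeness $27/37-\varepsilon$ and soundness $25/37+\varepsilon$. Under the exponential time hypothesis, it follows that the ratio $25/27+\varepsilon\approx0.926$ needs time $2^{N/\mathrm{polylog}N}$ on $N$-vertex graphs of bounded degree. We also prove, unconditionally, that sum-of-squares of degree $\Omega(N)$ has integrality ratio at most $23/25+\varepsilon=0.92+\varepsilon$.

The ratio $16/17$ is optimal for reductions that treat each equation by a separate gadget. Our first construction avoids this barrier by joining the auxiliary vertices of different equations with expanders. The second uses the auxiliary vertices as the variables of further equations. Neither reaches the Goemans--Williamson ratio.
\end{abstract}

\section{Introduction}
An NP-hardness proof says that a problem is unlikely to have a polynomial time algorithm. How much more it says depends on the size of the reduction. Recall that the \textit{exponential time hypothesis} (ETH), together with the sparsification lemma, asserts that 3SAT with $n$ clauses cannot be solved in time $2^{o(n)}$~\cite{IPZ01}. A reduction with output size $N=n^C$ then excludes only running time $2^{o(N^{1/C})}$. For approximation problems this loss can be real: unique games can be approximated in time $2^{N^{\gamma}}$, where $\gamma$ tends to zero with the completeness error~\cite{ABS15}.

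This paper is about \textit{Max-Cut}. Given a graph $G$, we want to split its vertices into two sides so that as many edges as possible go between them. We write $\mc(G)$ for the largest fraction of edges that can be cut, and we say that an algorithm has \textit{ratio} $\alpha$ if it always cuts a fraction at least $\alpha\cdot\mc(G)$. We consider two measures of cost. One is running time. The other is the degree $d$ in the \textit{sum-of-squares} (Lasserre) hierarchy of semidefinite relaxations, whose value on $G$ we denote by $\sos_d(G)$.

Goemans and Williamson~\cite{GW95} achieve the ratio $\alpha_{GW}\approx0.878$ in polynomial time. This is optimal under the unique games conjecture~\cite{KKMO07,MOO10}, and recent preprints prove that conjecture and give a direct proof that any better ratio is NP-hard~\cite{Ope26a,Ope26b}. We know of no version of these reductions that has nearly linear size. So they leave open the question of Arora, Barak and Steurer~\cite{ABS15} whether Max-Cut, like unique games, has better approximations in subexponential time. On the negative side of this question, the best ratio we are aware of is still $16/17$~\cite{Has01,TSSW00}, and Trevisan et al.\ proved that the gadgets behind it cannot be improved. Is $16/17$ the point at which Max-Cut becomes exponentially hard?

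\subsection{Our results}
We show that it is not, for either measure of cost. All graphs in the theorems below are simple and unweighted.

\subsubsection{A lower bound on running time}
\begin{theorem}\label{thm:time}
Assume ETH. For every $\varepsilon>0$ there are constants $C,\Delta$ such that no algorithm running in time $2^{N/(\log N)^C}$ has ratio $\frac{25}{27}+\varepsilon$ for Max-Cut on $N$-vertex graphs of maximum degree $\Delta$.
\end{theorem}

The good cuts in our instances are balanced, so the theorem also holds for Max-Bisection.

\subsubsection{A lower bound on sum-of-squares degree}
For the sum-of-squares hierarchy we need no hypothesis, and we get a better constant.

\begin{theorem}\label{thm:sos}
For every $\varepsilon>0$ there is $c>0$ such that for infinitely many $N$, there is an $N$-vertex graph $G$ with $\mc(G)\leq\frac{23}{33}+\varepsilon$ and $\sos_{cN}(G)\geq\frac{25}{33}$.
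\end{theorem}

The ratio $23/25$ is within $0.004$ of $11/12$, which is H{\aa}stad's bound for the more general problem Max-2Lin~\cite{Has01}. We stress that the two theorems are partial progress on the question of~\cite{ABS15}. They say nothing about ratios between $\alpha_{GW}$ and $23/25$.

\subsubsection{A linear size reduction}
Theorem~\ref{thm:time} rests on the following reduction, which uses no property of its input other than its value. An instance $\I$ of \textit{Max-3Lin} is a list of equations $x_ux_vx_w=b$, each in three distinct $\pm1$ variables, and $\val(\I)$ is the largest fraction of them that one assignment satisfies.

\begin{theorem}\label{thm:reduction}
For every $\varepsilon>0$ there are $\delta>0$, $\Delta$, and a polynomial time algorithm that maps any instance $\I$ of Max-3Lin with $m$ equations to a graph $G$ with at most $\Delta m$ vertices and maximum degree at most $\Delta$, such that
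\begin{enumerate}
\item if $\val(\I)\geq1-\delta$, then some bisection cuts at least a $\frac{27}{37}-\varepsilon$ fraction of the edges of $G$;
\item if $\val(\I)\leq\frac12+\delta$, then $\mc(G)\leq\frac{25}{37}+\varepsilon$.
\end{enumerate}
\end{theorem}

Here is the idea of both constructions. The gadget that gives $11/12$ for Max-2Lin joins an auxiliary vertex to four literals. As a Max-Cut instance it is bipartite, so one can cut all its edges by putting every literal on the same side. The usual remedy is a heavy edge between each literal and its negation. Such edges add weight and contribute nothing to the gap. We replace almost all of them by edges that destroy bipartiteness and also contribute to the gap.

\subsection{Other related work}
The ratio $16/17$ combines H{\aa}stad's theorem on Max-3Lin~\cite{Has01} with the gadgets of~\cite{TSSW00}, which follow the framework of Bellare, Goldreich and Sudan~\cite{BGS98}. Moshkovitz and Raz~\cite{MR10} made the reduction to Max-3Lin almost linear in size, and the PCP of Bafna, Minzer, Vyas and Yun~\cite{BMVY25} makes it quasi-linear. Grigoriev~\cite{Gri01} and Schoenebeck~\cite{Sch08} proved linear degree lower bounds for Max-3Lin, and gadgets carry such bounds to other problems (see Tulsiani~\cite{Tul09}). Larger gadgets have improved the hardness of Max-2Lin when the completeness is close to one~\cite{HHMOW17,Mar24}.

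Several of our ingredients are standard. Replacing vertices by clouds connected with expanders goes back to Papadimitriou and Yannakakis~\cite{PY91}, and the removal of weights to Crescenzi, Silvestri and Trevisan~\cite{CST01}. Edges between two neighbors of a common variable are used by Khot et al.~\cite{KKMO07}, where they also make folding unnecessary. Our pseudo-expectation is built from local distributions on closed sets, as in~\cite{BGMT12,BCK15,KMOW17}, and closed sets are defined by a predimension in the manner of Hrushovski~\cite{Hru93}. The theorems of~\cite{BCK15,KMOW17} need pairwise independent constraints. Ours are not pairwise independent, so we give a direct proof.

\subsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and collects known tools. Section~\ref{sec:reduction} describes the reduction and proves Theorems~\ref{thm:time} and~\ref{thm:reduction}. Section~\ref{sec:sos} proves Theorem~\ref{thm:sos}, and can be read independently of Section~\ref{sec:reduction}. Section~\ref{sec:conclusion} lists what remains open.

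\section{Preliminaries}\label{sec:prelim}
Let $G=(V,E)$ be a graph with edge weights $\omega$ of total $W$. A \textit{cut} is a function $f:V\to\{\pm1\}$, and its \textit{advantage} is $\adv(f):=-\sum_{uv\in E}\omega_{uv}f(u)f(v)$. The fraction of the weight that $f$ cuts is
\[
\cut_G(f)=\frac{W+\adv(f)}{2W}.
\]

\begin{definition}
A \textit{pseudo-expectation of degree $d$} is a linear functional $\pE$ on the polynomials of degree at most $d$ on $\{\pm1\}^V$ such that $\pE[1]=1$, and $\pE[p^2]\geq0$ whenever $\deg p\leq d/2$. We let $\sos_d(G)$ be the maximum of $\pE[\cut_G]$ over all such $\pE$.
\end{definition}

\subsection{Hardness of linear equations}
The next lemma is H{\aa}stad's reduction applied to the label cover instances of~\cite{BMVY25}, which have quasi-linear size, constant alphabet and arbitrarily small constant soundness.

\begin{lemma}[\cite{Has01,BMVY25}]\label{lem:pcp}
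For every $\delta>0$ there are a constant $C$ and a polynomial time reduction that maps a 3SAT formula with $n$ clauses to an instance $\I$ of Max-3Lin with $O(n(\log n)^C)$ equations, such that $\val(\I)\geq1-\delta$ if the formula is satisfiable, and $\val(\I)\leq\frac12+\delta$ otherwise.
\end{lemma}

\subsection{Expanders and simple graphs}
\begin{lemma}[see~\cite{HLW06}]\label{lem:expander}
For every $\gamma>0$ there is $D$ such that for every $k$, one can construct in time polynomial in $k$ a $D$-regular bipartite multigraph with $k$ vertices on each side, in which $|\E_{uv}[f(u)g(v)]-\E[f]\,\E[g]|\leq\gamma$ for all $\pm1$-valued $f,g$. Here $uv$ is a uniformly random edge.
\end{lemma}

\begin{lemma}[cf.~\cite{CST01}]\label{lem:simple}
For all $M$ and $\gamma>0$ there is $t$ with the following property. From a loopless multigraph $G$ on $V$ with multiplicities at most $M$, one can efficiently construct a simple graph $G'$ on $V\times[t]$ with $\mc(G')\leq\mc(G)+\gamma$, such that every cut $f$ of $G$ has the same value as the cut $(u,j)\mapsto f(u)$ of $G'$. The maximum degree grows by a factor of at most $t$.
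\end{lemma}
\begin{proof}
Let $t$ be a large multiple of $M$. For $1\leq\mu\leq M$, fix $H_\mu\subseteq[t]^2$ of size $\mu t^2/M$ such that
\[
\Big|\sum_{(i,j)\in H_\mu}a_ib_j-\frac{\mu}{M}\sum_{i,j}a_ib_j\Big|\leq\frac{\gamma t^2}{M}\qquad\text{for all }a,b\in\{\pm1\}^t.
\]
A random set of this size works, by Hoeffding's inequality and a union bound. Replace each edge of multiplicity $\mu$ by a copy of $H_\mu$. Given a cut of $G'$, let each $u\in V$ independently take the side of a random one of its $t$ copies. This loses at most $\gamma$ in expectation.
\end{proof}

\subsection{Threshold functions of five variables}
Up to permuting and negating the inputs, there are seven odd threshold functions on $\{\pm1\}^5$ (see~\cite{Isb59,Mur71}). Their weights are
\[
10000,\quad 31111,\quad 21110,\quad 32211,\quad 11100,\quad 22111,\quad 11111,
\]
and their degree one Fourier coefficients, multiplied by $8$, are respectively
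\begin{equation}\label{eqn:chow}
80000,\quad 71111,\quad 62220,\quad 53311,\quad 44400,\quad 44222,\quad 33333.
\end{equation}

\begin{lemma}\label{lem:chow}
For all reals $u_*,u_0,\dots,u_3$ there is a vector $(a_*,a_0,\dots,a_3)$, equal to $\frac18$ times a permutation of a vector in~\eqref{eqn:chow}, such that for uniform $s\in\{\pm1\}^4$,
\[
\E_s\Big|u_*+\sum_{i=0}^3u_is_i\Big|=|u_*|a_*+\sum_{i=0}^3|u_i|a_i.
\]
\end{lemma}
\begin{proof}
The left side equals $\E|\ell|$, where $\ell=|u_*|s_*+\sum_i|u_i|s_i$ and $s_*$ is a fifth random sign. Let $h$ be the sign of a small generic perturbation of $\ell$ with positive coefficients. Then $h$ is a monotone odd threshold function, and $\E|\ell|=\E[h\ell]$.
\end{proof}

\section{A reduction with clouds}\label{sec:reduction}
Let $\I$ have $m$ equations, and let $d_v$ be the number of equations that contain $v$. We add a reference variable $0$ with $x_0=1$, and regard it as the $0$th variable of every equation, so that $d_0=m$. A \textit{link of weight $\omega$} between two vertex sets of equal size is the expander of Lemma~\ref{lem:expander}, with total weight $\omega$ spread equally over its edges.

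\begin{center}
\begin{tabular}{|p{0.88\textwidth}|}
\hline
\texttt{CloudGraph}$(\I,\gamma)$
\begin{enumerate}
\item For each equation $c$ with right side $b_c$, create a vertex $(c,s)$ for each of the eight vectors $s\in\{\pm1\}^{\{0,1,2,3\}}$ with $s_0s_1s_2s_3=-b_c$.
\item For each variable $v$, including $0$, and each sign $\sigma$, let $Q(v,\sigma)$ be the set of all $(c,s)$ such that, for some $i$, $v$ is the $i$th variable of $c$ and $s_i=\sigma$. Create a set $P(v,\sigma)$ of $4d_v$ new vertices.
\item (\textit{Star links.}) For all $v$ and $\sigma$, link $Q(v,\sigma)$ to $P(v,\sigma)$ with weight $d_v/2$.
\item (\textit{Cloud links.}) For $v\neq0$, let $Q(v,\sigma,\tau):=Q(v,\sigma)\cap Q(0,\tau)$. For all signs $\tau,\tau'$, link $Q(v,+,\tau)$ to $Q(v,-,\tau')$, with weight $2d_v/9$ if $\tau\neq\tau'$ and weight $d_v/9$ if $\tau=\tau'$.
\item (\textit{Negation links.}) Link $P(v,+)$ to $P(v,-)$, with weight $d_v/48$ if $v\neq0$ and weight $5m/48$ if $v=0$.
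\end{enumerate}\\
\hline
\end{tabular}
\end{center}

The graph has $40m$ vertices and no loops. The three kinds of links have total weights $4m$, $2m$ and $m/6$, so $W=37m/6$. After multiplying all weights by $576D$ we obtain a multigraph of degree $O(D)$.

For a real function $f$ on the vertices, let $\adv^*(f)$ be the sum of $-\omega\,\E_X[f]\,\E_Y[f]$ over all links, where the link joins $X$ to $Y$ and has weight $\omega$. By Lemma~\ref{lem:expander}, $|\adv(f)-\adv^*(f)|\leq\gamma W$ for every cut $f$.

It is convenient to have a formula for the cloud links. Fix $v\neq0$. Choose a random equation $c$ containing $v$, say as its $i$th variable, and a random vertex $(c,s)$. Let $A_v,B_v,C_v,D_v$ be the expectations of $f(c,s)$ multiplied by $1$, $s_i$, $s_0$ and $s_0s_i$, respectively. Any three coordinates of $s$ are uniform and independent. Hence the mean of $f$ on $Q(v,\sigma,\tau)$ is $A_v+B_v\sigma+C_v\tau+D_v\sigma\tau$. Under the weights of Step~4, $\tau\tau'$ has mean $-1/3$. So the cloud links of $v$ contribute to $\adv^*(f)$ exactly
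\begin{equation}\label{eqn:cloud}
\frac{2d_v}{3}\Big(B_v^2-A_v^2+\frac{C_v^2-D_v^2}{3}\Big).
\end{equation}
The term $-A_v^2$ is what prevents the cut from putting all vertices $(c,s)$ on one side.

\begin{lemma}[Completeness]\label{lem:complete}
If $\val(\I)\geq1-\delta$, then some bisection $f$ has $\adv^*(f)\geq(\frac{17}{6}-O(\delta))m$.
\end{lemma}
\begin{proof}
Let $x$ be an optimal assignment. Put $f=-\sigma x_v$ on $P(v,\sigma)$. For an equation $c$ with variables $v_0=0,v_1,v_2,v_3$, put $f(c,s)=\frac12\sum_{i=0}^3s_ix_{v_i}$. Then $A_v=D_v=0$, $B_v=x_v/2$ and $C_v=1/2$. The star, cloud and negation links contribute $2m$, $2m/3$ and $m/6$, which sum to $17m/6$.

If $c$ is satisfied, the four terms $s_ix_{v_i}$ have product $-1$, and so $f(c,s)=\pm1$. For the other equations, redefine $f(c,s)=s_0$. This changes $\adv^*(f)$ by $O(\delta m)$. The resulting cut is a bisection, because $f(c,-s)=-f(c,s)$ and the sets $P(v,+),P(v,-)$ lie on opposite sides.
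\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
If $\val(\I)\leq\frac12+\delta$, then every cut $f$ has $\adv^*(f)\leq(\frac{13}{6}+O(\delta^{1/10}))m$.
\end{lemma}

We postpone the proof to Section~\ref{subsec:sound}, and first derive the two theorems.

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Scale \texttt{CloudGraph}$(\I,\gamma)$ to a multigraph and apply Lemma~\ref{lem:simple}. Since $\frac{37+17}{2\cdot37}=\frac{27}{37}$ and $\frac{37+13}{2\cdot37}=\frac{25}{37}$, Lemmas~\ref{lem:complete} and~\ref{lem:sound} give the two items when $\gamma$ and $\delta$ are small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Compose Lemma~\ref{lem:pcp} with Theorem~\ref{thm:reduction}, applied with a sufficiently small error. A formula with $n$ clauses becomes a bounded degree graph on $N=O(n(\log n)^{C'})$ vertices, and a cut within ratio $\frac{25}{27}+\varepsilon$ of the optimum tells whether the formula is satisfiable. With $C=C'+1$, time $2^{N/(\log N)^C}$ is $2^{o(n)}$.
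\end{proof}

\subsection{Proof of Lemma~\ref{lem:sound}}\label{subsec:sound}
The cloud links couple different equations, so a gadget by gadget analysis does not apply directly. We linearize~\eqref{eqn:cloud}, which gives each variable a few real parameters. The following lemma shows that the right sides of the equations are nearly independent of any such parameters.

\begin{lemma}\label{lem:parity}
Let $\val(\I)\leq\frac12+\delta$. Give each variable $v\neq0$ a sign $y_v$ and a point $\theta_v\in[-3,3]^3$. Let $\Gamma$ be a symmetric function of three such points whose absolute value and Lipschitz constant are $O(1)$. Then for a random equation $x_ux_vx_w=b$,
\[
\big|\E[b\,y_uy_vy_w\,\Gamma(\theta_u,\theta_v,\theta_w)]\big|=O(\delta^{1/10}).
\]
\end{lemma}
\begin{proof}
The polynomial $q(x)=\E[b\,x_ux_vx_w]$ is odd and multilinear, and it is at most $2\delta$ on sign vectors. Hence $|q(x)|\leq2\delta$ whenever $\|x\|_\infty\leq1$. Its symmetric trilinear form is
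\[
\tilde q(x,x',x'')=\frac1{48}\sum_{\epsilon\in\{\pm1\}^3}\epsilon_1\epsilon_2\epsilon_3\,q(\epsilon_1x+\epsilon_2x'+\epsilon_3x''),
\]
which is at most $9\delta$ in absolute value on such vectors.

Divide $[-3,3]^3$ into $O(\eta^{-3})$ cells of diameter $\eta$, and move each $\theta_v$ to the center of its cell. This changes the expectation by $O(\eta)$. Let $y^{(j)}$ agree with $y$ on the variables in the cell with center $j$, and be zero elsewhere. Since $\Gamma$ is symmetric, the expectation is now $\sum_{j,k,l}\Gamma(j,k,l)\tilde q(y^{(j)},y^{(k)},y^{(l)})=O(\delta\eta^{-9})$. Take $\eta=\delta^{1/10}$.
\end{proof}

The other ingredient is a finite computation. For a vector $(a_*,a_0,\dots,a_3)$ as in Lemma~\ref{lem:chow}, let $S_r$ be the sum of the $r$ largest of $a_0,\dots,a_3$, and define
\[
T(x,r):=8x\,a_*+96\,S_r+64\sum_{i=0}^3a_i^2.
\]
Up to the order of $a_0,\dots,a_3$ there are fifteen such vectors. Table~\ref{tab:T} lists them with the values of $T$ that we need.

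\begin{table}[ht]
\centering
\begin{tabular}{cc|cccc|ccc}
$8a_*$ & $8a_0,\dots,8a_3$ & $T(0,4)$ & $T(12,3)$ & $T(16,2)$ & $T(24,1)$ & $T(14,2)$ & $T(16,1)$ & $T(18,0)$\\
\hline
0 & 8\,0\,0\,0 & 160 & 160 & 160 & 160 & 160 & 160 & 64\\
0 & 6\,2\,2\,2 & 192 & 168 & 144 & 120 & 144 & 120 & 48\\
0 & 4\,4\,4\,0 & 192 & 192 & 144 & 96 & 144 & 96 & 48\\
1 & 7\,1\,1\,1 & 172 & 172 & 164 & 160 & 162 & 152 & 70\\
1 & 5\,3\,3\,1 & 188 & 188 & 156 & 128 & 154 & 120 & 62\\
2 & 6\,2\,2\,0 & 164 & 188 & 172 & 164 & 168 & 148 & 80\\
2 & 4\,4\,2\,2 & 184 & 184 & 168 & 136 & 164 & 120 & 76\\
3 & 5\,3\,1\,1 & 156 & 180 & 180 & 168 & 174 & 144 & 90\\
3 & 3\,3\,3\,3 & 180 & 180 & 156 & 144 & 150 & 120 & 90\\
4 & 4\,4\,0\,0 & 128 & 176 & 192 & 176 & 184 & 144 & 104\\
4 & 4\,2\,2\,2 & 148 & 172 & 164 & 172 & 156 & 140 & 100\\
5 & 3\,3\,1\,1 & 116 & 164 & 172 & 176 & 162 & 136 & 110\\
6 & 2\,2\,2\,0 & 84 & 156 & 156 & 180 & 144 & 132 & 120\\
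7 & 1\,1\,1\,1 & 52 & 124 & 140 & 184 & 126 & 128 & 130\\
8 & 0\,0\,0\,0 & 0 & 96 & 128 & 192 & 112 & 128 & 144\\
\hline
\multicolumn{2}{c|}{maximum} & 192 & 192 & 192 & 192 & 184 & 160 & 144
\end{tabular}
\caption{The values of $T(x,r)$.}\label{tab:T}
\end{table}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
The function $\adv^*$ is affine in the mean of $f$ on each set $P(v,\sigma)$. So we may assume that $f$ is constant on each of these sets, and write this constant as $-(e_v+o_v\sigma)$. One of $e_v,o_v$ is $\pm1$ and the other is $0$. Negating $f$ if necessary, we may also assume $e_0\in\{0,1\}$. For $v\neq0$, let
\[
\lambda_v:=\begin{cases}5/8&\text{if }e_0=e_v=1,\\ e_v/4&\text{otherwise.}\end{cases}
\]

\textit{Separating the equations.} In~\eqref{eqn:cloud}, drop the term $-D_v^2$, and use
\[
B_v^2=2B_v\cdot B_v-B_v^2,\qquad C_v^2=2C_v\cdot C_v-C_v^2,\qquad -A_v^2\leq-2\lambda_v\cdot A_v+\lambda_v^2.
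\]
In each of the three products, expand the second factor as an average over the equations that contain $v$. For an equation $c$, we write the subscript $i$ in place of its $i$th variable, and define
\begin{gather*}
u_*:=e_0+\sum_{i=1}^3\Big(e_i-\frac43\lambda_i\Big),\qquad u_0:=o_0+\frac49\sum_{i=1}^3C_i,\qquad u_i:=o_i+\frac43B_i\quad(i=1,2,3),\\
\kappa_c:=\frac16-\frac{5e_0^2}{24}+\sum_{i=1}^3\Big(\frac23\lambda_i^2-\frac{e_i^2}{24}-\frac23B_i^2-\frac29C_i^2\Big).
\end{gather*}
The star links contribute $\sum_c\E[f(c,s)\sum_{i=0}^3(e_i+o_is_i)]$, and a negation link of weight $\omega$ contributes $\omega(1-2e_v^2)$. Adding everything and using $|f|=1$, we get
\begin{equation}\label{eqn:separate}
\adv^*(f)\leq\sum_c\Big(\E_{s:\,s_0s_1s_2s_3=-b_c}\Big|u_*+\sum_{i=0}^3u_is_i\Big|+\kappa_c\Big).
\end{equation}

\textit{Removing the right sides.} The expectation in~\eqref{eqn:separate} equals the same expectation over all $s\in\{\pm1\}^4$, minus
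\[
b_c\cdot\E_s\Big[s_0s_1s_2s_3\Big|u_*+\sum_{i=0}^3u_is_i\Big|\Big].
\]
The last expectation is an odd function of each of $u_1,u_2,u_3$. So it has the form $y_1y_2y_3\,\Gamma(\theta_1,\theta_2,\theta_3)$, where $y_v$ is the sign of $o_v+\frac43B_v$ (either sign if this is zero), and
\[
\theta_v=\Big(e_v-\tfrac43\lambda_v,\ C_v,\ \big|o_v+\tfrac43B_v\big|\Big).
\]
The function $\Gamma$ is the same for all equations, and it is symmetric, bounded and Lipschitz. By Lemma~\ref{lem:parity}, we may let $s$ range over all of $\{\pm1\}^4$ in~\eqref{eqn:separate}, at a cost of $O(\delta^{1/10}m)$.

\textit{Bounding one equation.} Apply Lemma~\ref{lem:chow} to the term of $c$. Completing squares gives
\[
|u_i|a_i-\frac23B_i^2\leq|o_i|a_i+\frac23a_i^2\quad(i=1,2,3),\qquad
|u_0|a_0-\frac29\sum_{i=1}^3C_i^2\leq|o_0|a_0+\frac23a_0^2.
\]
Hence the term of $c$ is at most $\frac16+\Phi$, where
\[
\Phi:=|u_*|a_*+\sum_{i=0}^3|o_i|a_i+\frac23\sum_{i=0}^3a_i^2+\sum_{i=1}^3\Big(\frac23\lambda_i^2-\frac{e_i^2}{24}\Big)-\frac{5e_0^2}{24}.
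\]
It remains to show that $96\Phi\leq192$. If $\lambda_i=e_i/4$, then variable $i$ adds $\frac23e_i$ to $u_*$ and $0$ to the last sum. If $\lambda_i=5/8$, then it adds $\frac16$ to $u_*$ and $\frac{21}{96}$ to the last sum.

Suppose that $e_0=0$, and let $k$ of $e_1,e_2,e_3$ be nonzero. Then $|u_*|\leq2k/3$, and $4-k$ of the $o_i$ are nonzero. So $96\Phi\leq T(8k,4-k)$. Since $T(8,3)\leq T(12,3)$, this is at most $192$ by the first four columns of Table~\ref{tab:T}.

Suppose that $e_0=1$, and let $k$ of $e_1,e_2,e_3$ equal $1$. Then $-1\leq u_*\leq1+k/6$, and at most $3-k$ of the $o_i$ are nonzero. So $96\Phi\leq T(12+2k,3-k)+21k-20$. For $k=0,1,2,3$, the table bounds this by $172$, $185$, $182$ and $187$, respectively.
\end{proof}

\section{A gap for sum-of-squares}\label{sec:sos}
We now use the auxiliary vertices themselves as the variables of new random equations, in many layers. Each vertex is then both a variable and an auxiliary vertex. A cut gains from having most variables on one side only if it puts the auxiliary vertices on the other side, and it cannot do both in the long run. We describe the graph in Section~\ref{subsec:layers}, bound its cuts in Section~\ref{subsec:cuts}, and construct the pseudo-expectation in Section~\ref{subsec:pseudo}.

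\subsection{The layered graph}\label{subsec:layers}
Fix a small $\eta>0$. Let $\gamma=\eta^2$ and $L=\lceil\eta^{-3}\rceil$, let $K$ be a large enough integer depending on $\eta$, and let $n$ tend to infinity.

\begin{center}
\begin{tabular}{|p{0.88\textwidth}|}
\hline
\texttt{LayeredGraph}$(n,\eta)$
\begin{enumerate}
\item Take disjoint sets $V_0,\dots,V_L$ with $|V_t|=K^tn$, and let $V$ be their union. Let $\pi_1$ be uniform on $V_0$, and let $\pi_{t+1}=(1-\gamma)\pi_t+\gamma\cdot\mathrm{Unif}(V_t)$.
\item Each $v\in V_t$ with $t\geq1$ independently draws four \textit{parents} $p_1,\dots,p_4$ from $\pi_t$, and four uniform signs $s_1,\dots,s_4$.
\item The vertex set is $V\times\{\pm1\}$. For each $v\in V_t$ with $t\geq1$:
\begin{enumerate}
\item for each $i$ and $\sigma$, join $(v,\sigma)$ to $(p_i,-\sigma s_i)$ with weight $\frac1{8|V_t|}$;
\item join $(v,+)$ to $(v,-)$ with weight $\frac1{32|V_t|}$.
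\end{enumerate}
\end{enumerate}\\
\hline
\end{tabular}
\end{center}

The edges created for each of the $L$ layers have total weight $33/32$. For $x\in\{\pm1\}^V$ and $v\notin V_0$, write $z_i=s_ix_{p_i}$. We call $x$ \textit{valid at $v$} if
\[
z_1z_2z_3z_4=-1\qquad\text{and}\qquad x_v=\tfrac12(z_1+z_2+z_3+z_4).
\]
In this case the cut $f(u,\sigma)=\sigma x_u$ has advantage $\frac{17}{32|V_t|}$ on the edges created for $v\in V_t$.

\begin{lemma}[Soundness]\label{lem:layer-sound}
With probability $1-o(1)$, every cut of the layered graph has advantage at most $(\frac{13}{32}+O(\eta))L$.
\end{lemma}

\begin{lemma}[Completeness]\label{lem:layer-complete}
There is $c'=c'(\eta)>0$ such that with probability $1-o(1)$, there is a pseudo-expectation of degree $c'n$ on $\{\pm1\}^V$ that, for each $v\notin V_0$, agrees on $v$ and its parents with a distribution on assignments valid at $v$.
\end{lemma}

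\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Fix an outcome for which both lemmas hold. Every cut has value at most $\frac{33+13}{66}+O(\eta)=\frac{23}{33}+O(\eta)$. Substituting $f(u,\sigma)=\sigma x_u$ in the pseudo-expectation gives the value $\frac{33+17}{66}=\frac{25}{33}$. Multiplying the weights by $32|V_L|$ gives a loopless multigraph whose multiplicities are bounded in terms of $\eta$, so Lemma~\ref{lem:simple} applies. Giving all copies of a vertex the same variable preserves both the degree and the value of the pseudo-expectation. The final graph has $\Theta_\eta(n)$ vertices.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:layer-sound}}\label{subsec:cuts}
Write a cut as $f(u,\sigma)=e_u+o_u\sigma$, where one of $e_u,o_u$ is $\pm1$ and the other is $0$. For $v\in V_t$, let $X=\sum_ie_{p_i}$ and $Y=\sum_is_io_{p_i}$. The advantage on the edges created for $v$, multiplied by $4|V_t|$, is
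\begin{equation}\label{eqn:vertex}
\frac18+o_vY-e_vX-\frac{e_v^2}{4}\ \leq\ \frac18+\max\Big\{|Y|,\,|X-\nu|-\frac14\Big\}-\nu e_v,
\end{equation}
where the inequality holds for every real $\nu$. We choose $\nu$ according to the bias of the parents. Let $\nu(\cdot)$ be the odd function on $[-1,1]$ that interpolates linearly between the points
\[
(0,0),\quad(\eta,\tfrac14),\quad(0.145,\tfrac14),\quad(0.15,\tfrac74),\quad(1,\tfrac74).
\]

\begin{claim}\label{claim:bias}
Fix the cut on the layers below $t$, and let $b=\E_{p\sim\pi_t}[e_p]$. Over the choice of parents and signs,
\[
\E\max\Big\{|Y|,\,|X-\nu(b)|-\frac14\Big\}\leq\frac32+b\,\nu(b)+3\eta^2.
\]
\end{claim}
\begin{proof}
By symmetry assume $b\geq0$. Each of $S=X+Y$ and $S'=X-Y$ is a sum of four independent signs of mean $b$. Hence
\[
\E|S|=\frac32+3b^2-\frac{b^4}{2},\qquad \beta:=1-2\Pr[S>0]=\frac{3-12b-6b^2+4b^3+3b^4}{8}.
\]
Let $J=\Pr[S>0,\,S'>0]$, and let $q=\Pr[e_p=-1]$. The $i$th terms of $S$ and $S'$ form a pair that equals $(+,+)$ with probability $b+q$, $(-,-)$ with probability $q$, and each of $(+,-),(-,+)$ with probability $\frac{1-b}{2}-q$. Both events in $J$ are increasing. So for fixed $b$, the derivative of $J$ in $q$ is a sum of expected products of two nonnegative differences. Thus $J$ is smallest at $q=0$, which gives
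\[
J\geq3b^2(1-b)^2+4b^3(1-b)+b^4=3b^2-2b^3.
\]

Let $\nu\in[\frac14,\frac74]$. As $S$ and $S'$ are even integers, both are at distance at least $\frac14$ from $\nu$. So the maximum in the claim equals $\frac12(|S-\nu|+|S'-\nu|)$ when they lie on opposite sides of $\nu$, and is smaller by exactly $\frac14$ when they lie on the same side. The latter has probability $\beta+2J$, and $\E|S-\nu|=\E|S|+\nu\beta$. Therefore
\[
\E\max\Big\{|Y|,|X-\nu|-\frac14\Big\}-\frac32-b\nu\ \leq\ \frac32b^2+b^3-\frac{b^4}{2}+\Big(\nu-\frac14\Big)\beta-b\nu.
\]
For $\nu=\frac14$, the right side is at most $b(\frac32b+b^2-\frac14)$, which is at most $0$ for $b\leq0.15$. For $\nu=\frac74$, it equals $\frac1{16}(9-64b+6b^2+28b^3+b^4)$. This is convex on $[0,1]$ and negative at $0.145$ and at $1$, hence negative in between. For $\nu=0$, the left side is at most $\E|S|-\frac32\leq3b^2$. The left side is convex in $\nu$, and the claim follows from the definition of $\nu(b)$.
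\end{proof}

Now let $b_t=\E_{p\sim\pi_t}[e_p]$, and let $\bar e_t$ be the mean of $e_v$ over $V_t$. For a fixed cut of the layers below $t$, the maxima in~\eqref{eqn:vertex} with $\nu=\nu(b_t)$ are independent for different $v\in V_t$, and lie in $[0,6]$. By Hoeffding's inequality, their average exceeds its expectation by $\eta$ with probability at most $\exp(-\eta^2|V_t|/18)$. There are at most $4^{2|V_t|/K}$ cuts of the lower layers. So for large $K$, with probability $1-o(1)$, every cut satisfies
\[
4\,\adv(f)\leq\Big(\frac{13}{8}+O(\eta)\Big)L+\sum_{t=1}^L\nu(b_t)(b_t-\bar e_t).
\]
The last sum telescopes. Indeed, let $\Lambda$ be an antiderivative of $\nu$. Since $b_{t+1}-b_t=\gamma(\bar e_t-b_t)$ and $\nu$ is $O(1/\eta)$-Lipschitz,
\[
\nu(b_t)(b_t-\bar e_t)=\frac{\Lambda(b_t)-\Lambda(b_{t+1})}{\gamma}+O(\gamma/\eta).
\]
So the sum is $O(1/\gamma+L\gamma/\eta)=O(\eta L)$, which proves the lemma. \qed

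\subsection{Proof of Lemma~\ref{lem:layer-complete}}\label{subsec:pseudo}
Draw an arc from each $v\notin V_0$ to each of its four parents, keeping multiple arcs. Let $e(U,U')$ be the number of arcs from $U$ to $U'$, and let $e(U)=e(U,U)$. The \textit{ancestors} of $v$ are the elements reachable from $v$, including $v$ itself. There are at most $R:=4^{L+1}$ of them. An \textit{ideal} is a subset of $V$ that contains the ancestors of all its elements. Put
\[
\kappa:=\frac1{2R^2},\qquad\phi(U):=(1+\kappa)|U|-e(U).
\]
For an ideal, $e(U)=4|U\setminus V_0|$. So $\phi(U\cup U')+\phi(U\cap U')=\phi(U)+\phi(U')$ for all ideals $U,U'$.

An arc ends at any given element with probability at most $1/n$, and $|V|\leq2K^Ln$. So for $k\leq n$, the probability that some set of size $k$ contains more than $(1+\kappa/2)k$ arcs is at most
\[
\binom{|V|}{k}2^{4k}\Big(\frac kn\Big)^{(1+\kappa/2)k}\leq\Big(96K^L\Big(\frac kn\Big)^{\kappa/2}\Big)^k.
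\]
For a small enough $c=c(\eta)>0$, the sum of these bounds over $k\leq cn$ is $o(1)$. Call a set \textit{small} if it has at most $cn$ elements. From now on we assume that
\begin{equation}\label{eqn:sparse}
\frac\kappa2|U|\leq\phi(U)\leq2|U|\qquad\text{for all small }U.
\end{equation}

\begin{definition}
An ideal $A$ is \textit{closed} if $|A|\leq\kappa cn/8$, and $\phi(U)\geq\phi(A)$ for every small ideal $U\supseteq A$.
\end{definition}

\begin{claim}\label{claim:closed}
The empty set is closed, and so is the intersection of two closed sets. With $c'=\kappa^2c/(32R)$, every set $S$ of at most $c'n$ elements is contained in a closed set.
\end{claim}
\begin{proof}
The first statement follows from~\eqref{eqn:sparse}. Let $A,B$ be closed, and suppose that a small ideal $U\supseteq A\cap B$ has $\phi(U)<\phi(A\cap B)$. Then $|U|\leq cn/2$ by~\eqref{eqn:sparse}, so $U\cup A$ and $(U\cap A)\cup B$ are small. Hence
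\[
\phi(U)=\phi(U\cup A)-\phi(A)+\phi(U\cap A)\geq\phi(U\cap A).
\]
In the same way $\phi(U\cap A)\geq\phi(U\cap A\cap B)=\phi(A\cap B)$, a contradiction.

Finally, let $A$ minimize $\phi$ among the small ideals that contain $S$. Comparing $A$ with the set of ancestors of $S$ gives $\frac\kappa2|A|\leq2R|S|$. So $|A|\leq\kappa cn/8$, and $A$ is closed.
\end{proof}

For $v\notin V_0$, four times the indicator that $x$ is valid at $v$ is
\[
\psi_v=(1-z_1z_2z_3z_4)\Big(1+\frac{x_v}{2}(z_1+z_2+z_3+z_4)\Big).
\]
Its monomials are $1$, $x_vz_i$, $x_vz_iz_jz_k$ and $z_1z_2z_3z_4$. Note that no monomial uses exactly two of the arcs leaving $v$, and that $x_v$ occurs precisely when the number of arcs used is odd. For an ideal $U$, let $\Psi_U=\prod_{v\in U\setminus V_0}\psi_v$. This function depends only on $x_U$.

\begin{claim}\label{claim:marginal}
Let $A,B$ be closed, and let $U\supseteq A\cup B$ be a small ideal. If $g$ depends only on $x_{A\cup B}$, then $\E[g\Psi_U]=\E[g\Psi_{A\cup B}]$ for uniform $x$.
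\end{claim}
\begin{proof}
Expand the product of the $\psi_v$ with $v\in U\setminus(A\cup B\cup V_0)$. Each term selects a set $F$ of arcs. The term with $F=\emptyset$ gives the right side. Suppose that a term with $F\neq\emptyset$ has a nonzero expectation. For $v\notin A\cup B$, the exponent of $x_v$ has the parity of the total degree of $v$ in $F$. So all these degrees are even.

Let $Z$ be the set of elements outside $A\cup B$ that meet an arc of $F$. An element of $Z$ with no incoming arc in $F$ has an even, nonzero number of outgoing arcs in $F$. This number is not two, so it is four. Following arcs of $F$ backwards shows that every element of $Z$ is an ancestor of such an element. So at least $|Z|/R$ elements of $Z$ have degree four, and the rest have degree at least two. Summing the degrees,
\[
2e(Z)+e(Z,A)+e(Z,B)\geq2\Big(1+\frac1R\Big)|Z|.
\]
By symmetry assume that $e(Z)+e(Z,A)\geq(1+\frac1R)|Z|$.

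Let $U'\subseteq U$ consist of $A$ and all ancestors of $Z$, and let $M=|U'\setminus A|\leq R|Z|$. Each of the $M-|Z|$ elements of $U'\setminus(A\cup Z)$ receives an arc from $U'\setminus A$, and these arcs are not counted in $e(Z)+e(Z,A)$. Therefore
\[
e(U')-e(A)\geq M+\frac{|Z|}{R}\geq\Big(1+\frac1{R^2}\Big)M>(1+\kappa)M.
\]
This says that $\phi(U')<\phi(A)$, which is impossible as $A$ is closed.
\end{proof}

Taking $A=B=\emptyset$ shows that for every small ideal $U$, the function $\Psi_U$ is the density of a probability distribution $\mu_U$ on the assignments to $U$. This distribution is supported on assignments that are valid at every element of $U\setminus V_0$. The claim then says that $\mu_{A\cup B}$ is a marginal of $\mu_U$, and taking $A=B$, that $\mu_A$ is one too.

For a function $g$ of at most $c'n$ variables, let $\pE[g]=\E_{\mu_A}[g]$, where $A$ is any closed set that contains these variables. Two choices $A,A'$ give the same value, since $\mu_A$ and $\mu_{A'}$ are marginals of $\mu_{A\cup A'}$. So $\pE$ extends to a linear functional on polynomials of degree at most $c'n$, and it has the required local distributions.

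It remains to prove positivity. For a closed set $A$, let $H_A$ be the space of functions in $L^2(\mu_A)$ that are orthogonal to all functions of $x_{A'}$, for every closed $A'\subsetneq A$. By induction on $|A|$, every function of $x_A$ is $\mu_A$-almost surely a sum of elements of the spaces $H_{A'}$, over closed $A'\subseteq A$.

Let $A\neq B$ be closed, $g\in H_A$ and $h\in H_B$. We claim that $\E_{\mu_{A\cup B}}[gh]=0$. By symmetry assume $A\cap B\subsetneq A$. The density $\Psi_{A\cup B}$ is a function of $x_A$ times a function of $x_B$. So $x_A$ and $x_B$ are independent given $x_{A\cap B}$. Since $A\cap B$ is closed, $\E[g\mid x_{A\cap B}]=0$, and the claim follows.

Now write a polynomial of degree at most $c'n/2$ as a sum $p=\sum_Sg_S$ of multiples of monomials. For each $S$, choose a closed set $A_S\supseteq S$, and decompose $g_S=\sum_{A\subseteq A_S}g_{S,A}$ with $g_{S,A}\in H_A$. Applying Claim~\ref{claim:marginal} inside the union of $A_S$, $A_T$ and a closed set containing $S\cup T$, we obtain
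\[
\pE[g_Sg_T]=\E_{\mu_{A_S\cup A_T}}[g_Sg_T]=\sum_{A,B}\E_{\mu_{A\cup B}}[g_{S,A}\,g_{T,B}]=\sum_A\E_{\mu_A}[g_{S,A}\,g_{T,A}].
\]
Hence $\pE[p^2]=\sum_A\E_{\mu_A}[(\sum_Sg_{S,A})^2]\geq0$. \qed

\section{Conclusions}\label{sec:conclusion}
We have shown that Max-Cut stays exponentially hard below the ratio $16/17$: at $25/27$ for running time, under ETH and up to polylogarithmic factors in the exponent, and at $23/25$ for sum-of-squares degree. In both constructions the gain comes from letting an auxiliary vertex interact with more than its own equation.

The main question is still open. We do not know whether some ratio above $\alpha_{GW}$ can be achieved in time $2^{N^{0.99}}$, or by sum-of-squares of degree $o(N)$. Both of our constructions start from the gadget that gives $11/12$ for Max-2Lin, and going below that ratio seems to need a different starting point. We also do not know a worst case analogue of the layered graph. It would need a proof system of nearly linear size in which the auxiliary vertices can serve as positions of a further proof.

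\begin{thebibliography}{BMVY25}
\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak and D.~Steurer. Subexponential algorithms for unique games and related problems. \textit{J. ACM}, 62(5), 2015.
\bibitem[BCK15]{BCK15} B.~Barak, S.~O. Chan and P.~K. Kothari. Sum of squares lower bounds from pairwise independence. In \textit{STOC}, 2015.
\bibitem[BGMT12]{BGMT12} S.~Benabbas, K.~Georgiou, A.~Magen and M.~Tulsiani. SDP gaps from pairwise independence. \textit{Theory of Computing}, 8, 2012.
\bibitem[BGS98]{BGS98} M.~Bellare, O.~Goldreich and M.~Sudan. Free bits, PCPs, and nonapproximability: towards tight results. \textit{SIAM J. Comput.}, 27(3), 1998.
\bibitem[BMVY25]{BMVY25} M.~Bafna, D.~Minzer, N.~Vyas and Z.~Yun. Quasi-linear size PCPs with small soundness from HDX. In \textit{STOC}, 2025.
\bibitem[CST01]{CST01} P.~Crescenzi, R.~Silvestri and L.~Trevisan. On weighted vs unweighted versions of combinatorial optimization problems. \textit{Inform. and Comput.}, 167(1), 2001.
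\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \textit{Theoret. Comput. Sci.}, 259, 2001.
\bibitem[GW95]{GW95} M.~X. Goemans and D.~P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \textit{J. ACM}, 42(6), 1995.
\bibitem[H{\aa}s01]{Has01} J.~H{\aa}stad. Some optimal inapproximability results. \textit{J. ACM}, 48(4), 2001.
\bibitem[HHM$^+$17]{HHMOW17} J.~H{\aa}stad, S.~Huang, R.~Manokaran, R.~O'Donnell and J.~Wright. Improved NP-inapproximability for 2-variable linear equations. \textit{Theory of Computing}, 13, 2017.
\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial and A.~Wigderson. Expander graphs and their applications. \textit{Bull. Amer. Math. Soc.}, 43(4), 2006.
\bibitem[Hru93]{Hru93} E.~Hrushovski. A new strongly minimal set. \textit{Ann. Pure Appl. Logic}, 62(2), 1993.
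\bibitem[IPZ01]{IPZ01} R.~Impagliazzo, R.~Paturi and F.~Zane. Which problems have strongly exponential complexity? \textit{J. Comput. System Sci.}, 63(4), 2001.
\bibitem[Isb59]{Isb59} J.~R. Isbell. On the enumeration of majority games. \textit{Math. Tables Aids Comput.}, 13, 1959.
\bibitem[KKMO07]{KKMO07} S.~Khot, G.~Kindler, E.~Mossel and R.~O'Donnell. Optimal inapproximability results for MAX-CUT and other 2-variable CSPs? \textit{SIAM J. Comput.}, 37(1), 2007.
\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell and D.~Witmer. Sum of squares lower bounds for refuting any CSP. In \textit{STOC}, 2017.
\bibitem[Mar24]{Mar24} B.~Martinsson. On the NP-hardness approximation curve for Max-2Lin(2). In \textit{APPROX}, 2024.
\bibitem[MOO10]{MOO10} E.~Mossel, R.~O'Donnell and K.~Oleszkiewicz. Noise stability of functions with low influences: invariance and optimality. \textit{Ann. of Math.}, 171(1), 2010.
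\bibitem[MR10]{MR10} D.~Moshkovitz and R.~Raz. Two-query PCP with subconstant error. \textit{J. ACM}, 57(5), 2010.
\bibitem[Mur71]{Mur71} S.~Muroga. \textit{Threshold Logic and Its Applications}. Wiley, 1971.
\bibitem[Ope26a]{Ope26a} OpenAI. The unique games theorem. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem[Ope26b]{Ope26b} OpenAI. A direct proof of optimal Max-Cut hardness. Preprint, \texttt{github.com/openai/math}, 2026.
\bibitem[PY91]{PY91} C.~H. Papadimitriou and M.~Yannakakis. Optimization, approximation, and complexity classes. \textit{J. Comput. System Sci.}, 43(3), 1991.
\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \textit{FOCS}, 2008.
\bibitem[TSSW00]{TSSW00} L.~Trevisan, G.~B. Sorkin, M.~Sudan and D.~P. Williamson. Gadgets, approximation, and linear programming. \textit{SIAM J. Comput.}, 29(6), 2000.
\bibitem[Tul09]{Tul09} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \textit{STOC}, 2009.
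\end{thebibliography}

\end{document}
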